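\documentclass{article}
\usepackage{latexsym}
\usepackage{amsmath}
\usepackage{amsfonts}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{conjecture}{Conjecture}
\numberwithin{equation}{section}
\newcommand{\Pf}{\operatorname{Pfaff}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\begin{document}
\title{The decomposition of global conformal invariants:
A short proof by continuation in the dimension.}
\author{Claude}
\date{Autonomous unpublished manuscript}
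\maketitle

\begin{abstract}
We give a short proof of Alexakis's theorem, conjectured by Deser and
Schwimmer: a Riemannian scalar whose integral is conformally invariant is
the sum of a local conformal invariant, a divergence and a multiple of the
Pfaffian. The proof covers all even dimensions. It uses Weyl's invariant
theory, the Koszul complex and one computation with harmonic polynomials,
and it needs neither the ambient metric nor the algebraic Propositions of
the original proof.

The local conformal invariant is built in a variable dimension $N$, by
interpolating the values of the integrand on conformal normal scales. It has
at worst a simple pole at the given dimension, and the invariance of the
integral says that the residue is zero.
\end{abstract}
\tableofcontents

\section{Introduction}

Throughout, $n$ is a positive even integer. A {\it Riemannian invariant of
weight $-w$} is a real linear combination of complete contractions
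\begin{equation}
\label{contr}
contr(\nabla^{(m_1)}R\otimes\dots\otimes\nabla^{(m_s)}R),\qquad
\sum_{i=1}^s(m_i+2)=w,
\end{equation}
where $R$ is the curvature tensor of a metric $g$. {\it Riemannian vector
fields} are defined in the same way, with one index left free. An invariant
$W$ of weight $-w$ is a {\it local conformal invariant} if
$W(e^{2\phi}g)=e^{-w\phi}W(g)$ for all $g$ and $\phi$. We write $\Pf$ for the
Chern--Gauss--Bonnet integrand.

\begin{definition}
A Riemannian invariant $P$ of weight $-n$ gives rise to a ``global conformal
invariant'' if, on every closed oriented $n$-manifold $M$, the number
$\int_M P(g)dV_g$ depends only on the conformal class of $g$.
\end{definition}

The following was proposed by Deser and Schwimmer \cite{ds}.

\begin{conjecture}
\label{conj}
Every such $P$ is of the form
\begin{equation}
\label{decomp}
P=W+\dv T+c\cdot\Pf,
\end{equation}
with $W$ a local conformal invariant of weight $-n$, $T$ a Riemannian vector
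field of weight $1-n$, and $c\in\RR$.
\end{conjecture}

The aim of this paper is a new proof of:

\begin{theorem}[Alexakis]
\label{thm}
Conjecture \ref{conj} holds in every even dimension.
\end{theorem}

{\bf Earlier work on invariant integrals.} Gilkey \cite{gilkey} treated
integrals that are independent of the metric, and
Branson--Gilkey--Pohjanpelto \cite{bgp} treated locally conformally flat
metrics. Alexakis settled the case of undifferentiated curvature in
\cite{a:early}, and then proved Theorem \ref{thm} in the six papers
\cite{a:series}; see also \cite{a:book}. His argument occupies several
hundred pages. It takes its local conformal invariants from the
Fefferman--Graham ambient metric \cite{fg}, and its divergences from certain
algebraic Propositions, whose proof fills the last three papers of the
series. We bypass those Propositions and do not reprove them.

In the physics literature, Boulanger \cite{boul} classified Weyl anomalies by
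BRST methods. Boulanger--Fran\c{c}ois--Lazzarini \cite{bfl} used these methods
to give a classification of invariant integrals which also includes
Chern--Simons terms. That route builds on earlier computations of the local
BRST cohomology of diffeomorphisms and on a Weyl-covariant tensor calculus.
Neither is needed here, nor is the description of all local conformal
invariants in \cite{beg}.

\medskip
{\it Discussion of the borrowed ideas:} The induction on the number of
curvature factors is Alexakis's. So is the division of its step into a part
that removes the Schouten tensor and a part that treats the Weyl tensor.
Varying the dimension was the original heuristic of \cite{ds}, and it is how
Branson \cite{branson} defined $Q$-curvature. Other scalars with a linear
transformation law, like those built in section \ref{sec:constr}, appear in
\cite{fh,bg}. Conformal normal scales go back to Graham; see \cite{lp} and
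\cite[Chapter 8]{fg}. Section \ref{sec:koszul} proves a covariant Poincar\'e
lemma in the spirit of \cite{gilkey,bdk}. The contribution of this paper is
the interpolation of section \ref{sec:constr}, together with Lemmas
\ref{lemA} and \ref{lemB}, which show that its pole does no harm.

\medskip
{\bf Three definitions.} For a Riemannian invariant $P$, in any dimension,
let $\cE(P)$ be the Riemannian invariant of the same weight obtained by
integrating by parts in
\begin{equation}
\label{defE}
\int\frac{d}{ds}\Big|_{s=0}\big[P(e^{2s\phi}g)dV_{e^{2s\phi}g}\big]
=\int\phi\,\cE(P)(g)\,dV_g,\qquad\phi\in C_c^\infty .
\end{equation}
Every jet of a metric occurs on a torus, so the hypothesis of Conjecture
\ref{conj} gives $\cE(P)=0$ in dimension $n$. Likewise $\cE(\Pf)=0$ in
dimension $n$, and $\cE(\dv T)=0$ in all dimensions.

\begin{definition}
Let $\delta$ be the Euclidean metric on $\RR^n$. An invariant $P$ has
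``length $\ge k$'' if $P(\delta+th)=O(t^k)$ for every symmetric $2$-tensor
field $h$. In that case $P_k(h)$ stands for the coefficient of $t^k$.
\end{definition}

We keep $n$ fixed, let $N$ denote a variable dimension, and put
$$\epsilon=N-n.$$
Let $\cO$ be the ring of real rational functions of $N$ with no pole at
$N=n$.

\begin{definition}
A ``universal'' tensor is a finite $\cO$-linear combination of partial or
complete contractions of tensor products of $g$, the tensors $\nabla^{(m)}R$
and, where indicated, auxiliary tensors. A trace $g^{ij}g_{ij}$ is always
replaced by the coefficient $N$.
\end{definition}

A universal tensor can be evaluated in dimension $N$, both for $N=n$ and for
all large $N$. Products, contractions, covariant derivatives and substitutions
of universal tensors are again universal.

\begin{definition}
\label{defcont}
A Riemannian invariant $Q$ of weight $-n$ in dimension $n$ is ``continuable''
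if there exist a universal scalar $Q_N$ of weight $-n$ with $Q_n=Q$, and a
universal vector field $Z_N$ of weight $1-n$, such that
\begin{equation}
\label{defI}
I_N=\epsilon\,Q_N+\dv Z_N
\end{equation}
is a local conformal invariant in dimension $N$ for all large $N$.
\end{definition}

Continuable invariants form a vector space. This space contains every
divergence $\dv T$, as one sees by taking $Z_N=-\epsilon T$. Our induction
proves:

\begin{proposition}
\label{prop}
Let $n\ge4$ and let $P$ have weight $-n$, with $\cE(P)=0$ in dimension $n$.
Then $P=Q+c\cdot\Pf$ for some continuable $Q$ and some $c\in\RR$.
\end{proposition}

{\bf The rigorous statement of the four Lemmas:} In these statements the
dimension is $n\ge4$, and all scalar invariants have weight $-n$.

\begin{lemma}
\label{lemA}
If $Q$ is continuable, then $\cE(Q)$ is a local conformal invariant. If in
addition $\cE(Q)=0$, then $Q$ is the sum of a local conformal invariant and
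the divergence of a Riemannian vector field.
\end{lemma}

\begin{lemma}
\label{lemB}
Suppose that $P$ has length $\ge k$, where $k\ge3$, and that $\cE(P)$ is a
local conformal invariant. Then $\cE(P)$ has length $\ge k$.
\end{lemma}

\begin{lemma}
\label{lemC}
Suppose that $P$ and $\cE(P)$ both have length $\ge k$, where
$2\le k\le n/2$. Then, after subtracting from $P$ a divergence and a multiple
of $\Pf$, we can arrange that $P$ still has length $\ge k$ and that
\begin{equation}
\label{weylinv}
P_k(h+\phi\delta)=P_k(h)\quad\text{for all $h$ and all functions $\phi$.}
\end{equation}
\end{lemma}

\begin{lemma}
\label{lemD}
If $P$ has length $\ge k$, where $k\ge2$, and satisfies (\ref{weylinv}), then
there is a continuable $Q$ such that $P-Q$ has length $\ge k+1$.
\end{lemma}

{\it Proof that the Lemmas imply Proposition \ref{prop} and Theorem
\ref{thm}:} When $n=2$, $P$ is a multiple of the scalar curvature, hence of
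$\Pf$. Let $n\ge4$. For $k=2,\dots,\frac n2+1$ we construct a decomposition
\begin{equation}
\label{step}
P=Q+c\cdot\Pf+P',\qquad Q\text{ continuable},\quad P'\text{ of length}\ge k.
\end{equation}
A contraction (\ref{contr}) of weight $-n$ with just one factor is a
divergence, with respect to its outermost derivative. Hence for $k=2$ we may
take $c=0$ and $Q$ a divergence.

Suppose that (\ref{step}) has been constructed for some $k\le n/2$. Then
$\cE(P')=-\cE(Q)$. If $k=2$ this is zero. If $k\ge3$ it is a local conformal
invariant by Lemma \ref{lemA}, and so it has length $\ge k$ by Lemma
\ref{lemB}. In both cases we may apply Lemma \ref{lemC} to $P'$, and then
Lemma \ref{lemD}. This gives (\ref{step}) for $k+1$.

An invariant of weight $-n$ and length $\ge\frac n2+1$ is zero (see (R1)
below), so Proposition \ref{prop} follows. In the resulting equation
$P=Q+c\cdot\Pf$ we have $\cE(Q)=0$. The second half of Lemma \ref{lemA} now
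gives (\ref{decomp}). $\Box$

\subsection{Outline of the paper: The main strategy.}

In the notation (\ref{defI}), $I_N/\epsilon$ is a local conformal invariant
which agrees with $Q_N$ up to a divergence. It has at most a simple pole at
$N=n$, and the content of Lemma \ref{lemA} is that its residue is $\cE(Q)$.
We make no attempt to remove this pole at the intermediate steps of the
induction. The residues are carried along, and Lemma \ref{lemB} shows that
they are always long enough for the next step to go through. At the end they
add up to $\cE(P)=0$.

Section \ref{sec:prelim} collects classical facts and one computation in flat
space. Lemmas \ref{lemA} and \ref{lemB} are proven in section \ref{sec:AB},
Lemma \ref{lemC} in section \ref{sec:koszul}, and Lemma \ref{lemD} in section
\ref{sec:constr}. The four proofs are independent of each other.

\section{Notation and preliminary results.}
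\label{sec:prelim}

\subsection{Some classical tools.}

We recall the description of Riemannian invariants in \cite{abp}, which rests
on Weyl's theorem \cite{weyl} that $O(n)$-equivariant polynomials in tensors
are linear combinations of contractions. In normal coordinates $y$ we have
$g=\delta+h$ with $h_{ij}(y)y^j=0$. This linear condition is the only
constraint on the Taylor coefficients of $h$, and it forces $h=O(|y|^2)$.
These coefficients and the tensors $\nabla^{(m)}R(0)$ are equivariant
polynomials in each other, without constant terms. Two consequences are:

\begin{enumerate}
\item[(R1)] $P$ has length $\ge k$ if and only if it is a combination of
contractions (\ref{contr}) with $s\ge k$. Then $P_k(h)$ arises from the terms
with $s=k$ by linearizing each factor at $\delta$. In particular, in weight
$-n$ we have $P=0$ if $2k>n$.

\item[(R2)] A linear constant-coefficient differential expression in $h$
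vanishes on all Lie derivatives $h=\cL_\xi\delta$ if and only if it is a
combination of components of the linearized tensors
$\nabla^{(m)}R$.\footnote{To see this, differentiate at $t=0$ the passage to
normal coordinates for $\delta+th$.}
\end{enumerate}

Let $P$ have weight $-n$ and length $\ge k$, where $k\ge2$. The {\it
polarization} of $P_k$ is the symmetric $k$-linear differential expression $L$
with $L(h,\dots,h)=P_k(h)$. By (R1), each of its terms has $n$ derivatives, at
least two of them on each argument. As a function of the jet of $u$, the
density $P(\delta+u)dV_{\delta+u}$ has a Taylor series beginning with
$L(u,\dots,u)dy$. Differentiate it at $u=th$ in the direction
$2\phi(\delta+th)$ and compare with (\ref{defE}). We find that $\cE(P)$ has
length $\ge k-1$, and that
\begin{equation}
\label{variation}
\int\phi\,\cE(P)_{k-1}(h)\,dy=2k\int L(\phi\delta,h,\dots,h)\,dy,
\qquad\phi\in C_c^\infty(\RR^n).
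\end{equation}

Next, let $U$ be a universal scalar of weight $-n$. The transformation laws of
$R$ and $\nabla$ show that $e^{n\phi}U(e^{2\phi}g)$ is a universal scalar in
the curvature and the tensors $\nabla^{(m)}\phi$, $m\ge1$. Consequently
$\cE(U)$, computed in dimension $N$, is universal too.

\begin{lemma}
\label{dimension}
(a) If a universal scalar in the curvature and the derivatives of a function
vanishes in dimension $N$ for all large $N$, then it vanishes in dimension
$N=n$.

(b) If a real linear combination of contractions (\ref{contr}) of weight $-n$
vanishes in dimension $n$, then it vanishes in every dimension $N>n$.
\end{lemma}

Part (b) is due to Gilkey; see \cite{gps}. The short proofs of both parts are
in the Mini-Appendix \ref{mini}.

\subsection{A computation in flat space.}

For $b,y\in\RR^N$ with $|b||y|<1$, set
$$\Omega(b,y)=1-2b\cdot y+|b|^2|y|^2,\qquad
G_\epsilon(b,y)=\frac{\Omega(b,y)^{-\epsilon}-1}{\epsilon},\qquad
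G_0=-\log\Omega .$$
These functions are symmetric in $b$ and $y$. For $b\ne0$ and $b^*=b/|b|^2$
we have
\begin{equation}
\label{omega}
\Omega(b,y)=|b|^2|y-b^*|^2 .
\end{equation}
For a homogeneous polynomial $B$ of degree $r\ge1$ on $\RR^N$, define another
one by
$$(\Gamma_rB)(b)=B(\partial_y)G_\epsilon(b,y)\big|_{y=0}.$$
We identify such polynomials with symmetric $r$-tensors.

\begin{lemma}
\label{kernel}
Let $1\le r<n$. Then $\Gamma_r$ is invertible for $N=n$ and for all large $N$,
and $\Gamma_r^{-1}B$ is a universal tensor in $B$.
\end{lemma}

{\it Proof:} Let $H$ be a homogeneous harmonic polynomial of degree $\ell$,
and write $(a)_j=a(a+1)\cdots(a+j-1)$, $(a)_0=1$. We have
\begin{align*}
\Delta|z|^{-2a}&=4a(a+1-\tfrac N2)|z|^{-2a-2},\\
H(\partial)|z|^{-2a}&=(-2)^\ell(a)_\ell\,H(z)|z|^{-2a-2\ell};
\end{align*}
in the second formula all other terms contain a trace of $H$ and so vanish.
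Apply these with $z=y-b^*$, using (\ref{omega}). For $r=2m+\ell$ we obtain
\begin{equation}
\label{eigen}
\Gamma_r\big(|y|^{2m}H\big)=
2^r\,(\epsilon+1)_{m+\ell-1}\,(\epsilon+1-\tfrac N2)_m\;|b|^{2m}H(b).
\end{equation}
The computation is valid for any real $\epsilon\neq0$, and by continuity for
$\epsilon=0$. The spaces $\{|y|^{2m}H\}$, $0\le m\le r/2$, span all homogeneous
polynomials of degree $r$, so (\ref{eigen}) diagonalizes $\Gamma_r$. With
$\epsilon=N-n$, the eigenvalue is a polynomial in $N$ whose value at $N=n$ is
$2^r(m+\ell-1)!\,(1-\frac n2)_m$. This is not zero, since $m<n/2$. So the
reciprocal eigenvalues belong to $\cO$.

On the same spaces, $|y|^2\Delta$ has the eigenvalues $2m(2r-2m+N-2)$, which
are distinct for $N>0$. By Lagrange interpolation, $\Gamma_r^{-1}$ is a
polynomial in $|y|^2\Delta$ with coefficients in $\cO$. On symmetric tensors
$|y|^2\Delta$ is the universal operation
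$B\mapsto r(r-1)\Sym(g\otimes\operatorname{tr}B)$. $\Box$

\subsection{Mini-Appendix: Proof of Lemma \ref{dimension}.}
\label{mini}

A complete contraction in the curvature and the derivatives of $\phi$ keeps
its value when $(M^n,g,\phi)$ is replaced by its product with a flat
$\RR^{N-n}$.

(a) Write the scalar as $\sum a_l(N)C^l(g,\phi)$, and fix $n$-dimensional data
and a point. By the above remark, this rational function of $N$ vanishes at
all large integers. Hence it vanishes at $N=n$.

(b) In dimension $N$, write the combination as an $O(N)$-invariant polynomial
$p(h)$ in the Taylor coefficients $\partial^\alpha h_{ij}(0)$, $|\alpha|\ge2$,
in normal coordinates. A monomial has at most $n/2$ factors, and so at most
$2n$ indices. By invariance under coordinate reflections, each value of an
index occurs in it an even number of times. Thus $p=\sum_{|A|\le n}p_A$, where
$p_A$ collects the monomials whose set of index values is exactly
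$A\subset\{1,\dots,N\}$.

Let $h_A$ arise from $h$ by discarding all Taylor coefficients with an index
outside $A$. Then $\delta+h_A$ is again in normal form, and for $|A|\le n$ it
is the product of an $n$-dimensional metric with a flat one. Hence
$0=p(h_A)=\sum_{A'\subset A}p_{A'}(h)$. By induction on $|A|$, every $p_A(h)$
is zero. $\Box$

\section{Proof of Lemmas \ref{lemA} and \ref{lemB}: A study of the residue.}
\label{sec:AB}

\subsection{Proof of Lemma \ref{lemA}.}

Let $Q_N,Z_N,I_N$ be as in Definition \ref{defcont}, with $N$ large. Under
$g\mapsto e^{2\phi}g$ the density $I_NdV$ is multiplied by
$e^{\epsilon\phi}$, so $\cE(I_N)=\epsilon I_N$ in dimension $N$. Apply $\cE$
to (\ref{defI}) and divide by $\epsilon$. We get the first of the two
identities
$$\cE(Q_N)=I_N,\qquad e^{n\phi}I_N(e^{2\phi}g)=I_N(g),$$
and the second holds by assumption. By Lemma \ref{dimension}(a) both remain
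true for $N=n$. So $\cE(Q)=I_n$ is a local conformal invariant.

Now suppose that $\cE(Q)=0$. Let $Z_n$ denote the expression $Z_N$ with its
coefficients frozen at $N=n$; it makes sense in every dimension. In dimension
$n$ we have $\dv Z_n=I_n=0$. By Lemma \ref{dimension}(b), $\dv Z_n=0$ in all
higher dimensions as well. Therefore the {\it universal} scalar
$$W_N=Q_N+\dv\frac{Z_N-Z_n}{N-n}$$
equals $I_N/\epsilon$ for large $N$, and is a local conformal invariant in
those dimensions. By Lemma \ref{dimension}(a), $W_n$ is a local conformal
invariant in dimension $n$. It differs from $Q$ by a divergence. $\Box$

\subsection{Proof of Lemma \ref{lemB}.}

Put $I=\cE(P)$ and $j=k-1\ge2$. We know that $I$ has length $\ge j$, and we
must show that $I_j=0$. Consider the equation
\begin{equation}
\label{moment}
\int\phi\,I_j(h)\,dy=0\quad\text{for all compactly supported }h.
\end{equation}
We prove it for larger and larger classes of functions $\phi$.

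\medskip
{\it Affine functions:} When $h$ has compact support, (\ref{variation}) holds
for all smooth $\phi$. Its right hand side vanishes for affine $\phi$, because
$L$ differentiates its first argument at least twice.

\medskip
{\it Polynomials of degree $<n$:} Fix $h$, let $z$ lie outside its support,
and consider the inversion $\sigma(y)=z+(y-z)/|y-z|^2$. The tensor
$h'=|y-z|^4\sigma^*h$ has compact support in $\RR^n\setminus\{z\}$, and
$$\sigma^*(\delta+th)=|y-z|^{-4}(\delta+th').$$
The density $I\,dV$ is conformally invariant. Taking coefficients of $t^j$, we
get the equality of densities $I_j(h')dy=\sigma^*(I_j(h)dy)$. Apply the affine
case to $h'$ and change variables:
$$\int\frac{y-z}{|y-z|^2}\,I_j(h)\,dy=0 .$$
Hence $\int\log|y-z|^2\,I_j(h)\,dy$ is independent of $z$ for large $|z|$. Put
$z=b^*$, and use (\ref{omega}) together with $\int I_j(h)dy=0$. It follows that
$\int G_0(b,y)I_j(h)\,dy$ is constant for $b$ near $0$.

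Apply $B(\partial_b)$ at $b=0$, with $B$ homogeneous of degree $r$,
$1\le r<n$. Since $G_0$ is symmetric, we obtain (\ref{moment}) for
$\phi=\Gamma_rB$. By Lemma \ref{kernel}, every homogeneous polynomial of
degree $r$ is of this form.

\medskip
{\it All smooth functions:} Polarize $I_j$ and integrate by parts:
$$\int\phi\,I_j(h_1,\dots,h_j)\,dy=
\int\langle h_1,D(\phi,h_2,\dots,h_j)\rangle\,dy .$$
Here $D$ is a multilinear differential expression with constant coefficients.
Each of its terms has $n$ derivatives, at least two of which fall on $h_2$; this
is where we use $j\ge2$. So the value of $D$ at a point depends only on the
$(n-2)$-jet of $\phi$ there. We have shown that $D=0$ for polynomials $\phi$ of
degree $<n$, and hence $D=0$ for all $\phi$. Thus (\ref{moment}) holds for
every $\phi$, and $I_j=0$. $\Box$

\section{Proof of Lemma \ref{lemC}: How to remove the Schouten tensor from the
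shortest terms.}
\label{sec:koszul}

\subsection{Codification of the claim.}

Let $V=\RR^n$ and $\cD=\RR[\partial_1,\dots,\partial_n]$. In this section a
{\it module} is a graded $\cD$-module with a compatible action of $O(n)$. All
our modules are bounded below and finite-dimensional in each degree. Tensor
products are taken over $\RR$, and each $\partial_i$ acts on them by the
Leibniz rule. We write $H_0(X)=X/\sum\partial_iX$ for the quotient of $X$ by
divergences.

Let $\cH,\cV,\cF$ be the modules of scalar linear constant-coefficient
differential expressions in a symmetric $2$-tensor $h$, a vector field $\xi$
and a function $\phi$, respectively. They are free over $\cD$. The degree is
the number of derivatives, reduced by one in the case of $\cV$. Their tensor
products are the corresponding spaces of multilinear expressions. The
substitutions $h=\cL_\xi\delta$ and $h=\cL_\xi\delta+\phi\delta$ give the
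middle maps of two exact sequences, which define the modules at their ends:
\begin{equation}
\label{resol}
\begin{split}
&0\to\cR\to\cH\to\cV\to K_\cR\to0,\\
&0\to\cW\to\cH\to\cV\oplus\cF\to K_\cW\to0 .
\end{split}
\end{equation}
By (R2), $\cR$ is spanned by the derivatives of the linearized curvature, so it
begins in degree 2. Its submodule $\cW$ consists of the expressions that also
vanish on all $h=\phi\delta$. The linearized Schouten tensor of $\phi\delta$ is
$-\frac12\partial_i\partial_j\phi$. Hence the substitution $h=\phi\delta$ gives
an exact sequence
\begin{equation}
\label{WRF}
0\to\cW\to\cR\to\cF_{\ge2}\to0,
\end{equation}
where $\cF_{\ge2}\subset\cF$ is the part of degree at least 2.

\begin{lemma}
\label{poincare}
Let $X=X_1\otimes\dots\otimes X_{k-1}$, where each $X_i$ is $\cR$ or $\cW$.
The $O(n)$-invariant part of the kernel of
\begin{equation}
\label{map}
H_0(\cF_{\ge2}\otimes X)\longrightarrow H_0(\cF\otimes X)
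\end{equation}
has dimension at most one, and it lies in degree $2k$.
\end{lemma}

{\it Proof that Lemma \ref{poincare} implies Lemma \ref{lemC}:} The
polarization $L$ of $P_k$ is an invariant element of $\cR^{\otimes k}$ of
degree $n$. By hypothesis $\cE(P)_{k-1}=0$, so (\ref{variation}) gives, for
compactly supported arguments,
\begin{equation}
\label{intzero}
\int L(h_1,\dots,h_k)\,dy=0\quad\text{whenever some $h_i$ is of the form }
\phi\delta .
\end{equation}
This property is unaffected if we add a divergence to $L$. Note also that every
element of $\cF\otimes X$ is equal modulo divergences to $\phi\cdot x$ for some
$x\in X$. If its integral always vanishes, then $x=0$, and so its class in
$H_0(\cF\otimes X)$ is zero.

\medskip
{\it The case $2k<n$:} We show, for $j=0,\dots,k$, that $L$ has the same class
in $H_0(\cR^{\otimes k})$ as an invariant element
$L_j\in\cW^{\otimes j}\otimes\cR^{\otimes(k-j)}$ of degree $n$. Take $L_0=L$.
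Given $L_j$ with $j<k$, regard it as an element of $\cR\otimes X$, where $\cR$
is its $(j+1)^{st}$ factor and $X$ is the product of the others. By
(\ref{WRF}), the sequence
$$H_0(\cW\otimes X)\to H_0(\cR\otimes X)\to H_0(\cF_{\ge2}\otimes X)$$
is exact. By (\ref{intzero}), the image of $L_j$ in the last space lies in the
kernel of (\ref{map}). This image is invariant and has degree $n\ne2k$, so it
is zero by Lemma \ref{poincare}. Hence the class of $L_j$ comes from an element
$L_{j+1}\in\cW\otimes X$, which we make invariant by averaging over $O(n)$.

We conclude that $L=L_k+\partial_iJ^i$, with $L_k\in\cW^{\otimes k}$ and with
$J^i\in\cR^{\otimes k}$ of degree $n-1$. By averaging again, we may take $J$
equivariant. By (R2) and Weyl's theorem, $J^i(h,\dots,h)$ is a combination of
partial contractions of $k$ linearized factors $\nabla^{(m)}R$. Let $T$ be the
Riemannian vector field given by the same contractions. Then $P-\dv T$ has
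length $\ge k$, and its leading term $L_k(h,\dots,h)$ satisfies
(\ref{weylinv}).

\medskip
{\it The case $2k=n$:} Take $X=\cR^{\otimes(k-1)}$. The module
$\cF_{\ge2}\otimes X$ begins in degree $n$, so it contains no nonzero
divergences of that degree. Let $L^{\Pf}$ be the polarization of $\Pf_k$. Since
$\cE(\Pf)=0$, it also satisfies (\ref{intzero}). By Lemma \ref{poincare}, the
two expressions
$$L(\phi\delta,h_2,\dots,h_k),\qquad L^{\Pf}(\phi\delta,h_2,\dots,h_k)$$
lie in a space of dimension at most one. The second is not zero: the linearized
curvature of $|y|^2\delta$ is a nonzero multiple of the curvature tensor of the
round sphere, so $\Pf_k(|y|^2\delta)\ne0$. Hence for some $c$, the expression
$L-cL^{\Pf}$ vanishes when its first argument is $\phi\delta$. By symmetry the
same holds in each argument, and $P-c\cdot\Pf$ satisfies (\ref{weylinv}).
$\Box$

\subsection{Proof of Lemma \ref{poincare}.}

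For a module $Y$, let $H_p(Y)$ be the homology of the Koszul complex
$\Lambda^pV\otimes Y$, whose differential is the divergence
$u^{i_1\dots i_p}\mapsto\partial_{i_1}u^{i_1i_2\dots i_p}$. We give
$\Lambda^pV$ the degree $p$. Short exact sequences of modules then yield long
exact sequences in homology, which respect the degree and the action of $O(n)$.

If $F$ is free over $\cD$, then so is $F\otimes Y$.\footnote{It suffices to
consider $F=\cD$. The map $p\otimes u\mapsto p\cdot(1\otimes u)$ turns the
action on the first factor into the Leibniz action. It is bijective, being the
identity plus terms of lower degree in the first factor.} The Koszul complex of
a free module is exact in positive homological degree, so
$H_p(F\otimes Y)=0$ for $p\ge1$.

Let $K_0=\cF/\cF_{\ge2}$. As $\cF$ is free, the kernel of (\ref{map}) is
isomorphic to $H_1(K_0\otimes X)$. In each sequence (\ref{resol}) the two
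middle terms are free. Splitting it into two short exact sequences and
tensoring with $Y$, we obtain
$$H_p(X_i\otimes Y)\cong H_{p+2}(K_{X_i}\otimes Y),\qquad p\ge1 .$$
We use this once for each of the $k-1$ factors of $X$. The kernel of
(\ref{map}) is thus isomorphic to
$H_{2k-1}(K_0\otimes K_{X_1}\otimes\dots\otimes K_{X_{k-1}})$, which is a
subquotient of
\begin{equation}
\label{chains}
\Lambda^{2k-1}V\otimes K_0\otimes K_{X_1}\otimes\dots\otimes K_{X_{k-1}} .
\end{equation}
By complete reducibility, it is enough to count the invariants in
(\ref{chains}).

Evaluation at the origin pairs differential expressions with polynomial
fields, perfectly in each degree. Under this pairing $K_\cR$ is dual to the
space of Killing fields of $\RR^n$, and $K_\cW$ to the space of conformal
Killing fields. Since $n\ge3$, the latter is spanned by translations,
rotations, the dilation and the special conformal fields. So, as
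representations of $O(n)$ and with degrees as subscripts,
\begin{gather*}
K_0=\RR_0\oplus V_1,\qquad K_\cR=V_{-1}\oplus(\Lambda^2V)_0,\\
K_\cW=V_{-1}\oplus(\Lambda^2V)_0\oplus\RR_0\oplus V_1 .
\end{gather*}
By Weyl's theorem, the invariants in each summand of (\ref{chains}) are spanned
by the ways of joining the indices in pairs by $\delta$. No two of the $2k-1$
antisymmetric indices can be joined to each other. The remaining factors carry
at most $1+2(k-1)=2k-1$ indices. Hence invariants can occur only in the summand
$$\Lambda^{2k-1}V\otimes V_1\otimes(\Lambda^2V)_0^{\otimes(k-1)},$$
where all the admissible pairings agree up to sign. This summand has degree
$(2k-1)+1=2k$. $\Box$

\section{Proof of Lemma \ref{lemD}: Interpolation on normal scales.}
\label{sec:constr}

Using (R1), write $P$ as a real combination of contractions with at least $k$
factors. This formula defines $P$ in every dimension. Below, $(M,g)$ has
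dimension $N$, where $N=n$ or $N$ is large, and $x$ is a point of $M$.

\subsection{Preliminary work: Normal scales.}

The Schouten tensor $S=\frac1{N-2}\big(Ric-\frac{Scal}{2(N-1)}g\big)$ is
universal, since $n\ge4$. It transforms by
\begin{equation}
\label{schouten}
S(e^{2\omega}g)=S(g)-\nabla^{(2)}\omega+d\omega\otimes d\omega
-\tfrac12|d\omega|^2g .
\end{equation}

\begin{definition}
A function $\omega$ is ``normal for $g$ at $x$'' if the total symmetrizations
$\Sym\nabla^{(r-2)}S$, $2\le r\le n$, computed for the metric $e^{2\omega}g$,
vanish at $x$.
\end{definition}

This is a condition on the metric $e^{2\omega}g$ alone. It involves only the
$n$-jet of $\omega$ at $x$, and it is unaffected by adding a constant to
$\omega$. By (\ref{schouten}), the transformation law of $\nabla$ and the Ricci
identity, its $r^{th}$ equation has the form
$$\Sym\nabla^{(r)}\omega=U_r\quad\text{at }x,$$
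where $U_r$ is universal in the curvature of $g$ and the tensors
$\Sym\nabla^{(i)}\omega$, $1\le i<r$. These symmetrized derivatives are the
partial derivatives of $\omega$ at $x$ in normal coordinates, so they can be
prescribed freely. Solving recursively, we find for each $b\in T_xM$ exactly
one normal $n$-jet $\omega_b$ with
$$\omega_b(x)=0,\qquad\nabla\omega_b(x)=2b .$$
For $r\le n$, the tensor $\nabla^{(r)}\omega_b(x)$ is universal in $b$ and the
curvature. It is homogeneous of degree $r$, if $b$ is given degree 1 and
$\nabla^{(m)}R$ degree $m+2$. When $g=\delta$ and $x=0$ we have
\begin{equation}
\label{flat}
\omega_b=-\log\Omega(b,\cdot),
\end{equation}
because by (\ref{omega}) the metric $\Omega^{-2}\delta$ is, for $b\neq0$, the
pull-back of a flat metric by an inversion.

\subsection{The construction of $Q_N$.}

Define
$$f_b=\frac{e^{\epsilon\omega_b}-1}{\epsilon}
=\sum_{i\ge1}\frac{\epsilon^{i-1}\omega_b^i}{i!},\qquad
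p(b)=P(e^{2\omega_b}g)(x).$$
The series defines $f_b$ for $\epsilon=0$ as well. We have $f_b(x)=0$. The
quantities $\nabla^{(r)}f_b(x)$ and $p(b)$ are universal in $b$ and the
curvature, and are homogeneous of degrees $r$ and $n$ in the above sense. Hence
their degrees as polynomials in $b$ are at most $r$ and $n$. The terms of
exactly these degrees in $b$ contain no curvature, so they can be read off from
(\ref{flat}). We conclude:

\begin{enumerate}
\item The part of $\nabla^{(r)}f_b(x)$ of degree $r$ in $b$ is
$\partial_y^{(r)}G_\epsilon(b,y)|_{y=0}$.
\item The polynomial $p(b)$ has degree $<n$, since $P$ vanishes on flat
metrics.
\end{enumerate}

\begin{lemma}
\label{interp}
There are a unique number $Q_N$ and unique symmetric $r$-tensors $B_r$ at $x$,
$1\le r<n$, such that
\begin{equation}
\label{interpeq}
Q_N+\sum_{r=1}^{n-1}B_r\cdot\nabla^{(r)}f_b(x)=p(b)
\quad\text{for all }b\in T_xM .
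\end{equation}
They are universal tensors in the curvature, homogeneous of degrees $n$ and
$n-r$.
\end{lemma}

{\it Proof:} Write $[\,\cdot\,]_r$ for the part of degree $r$ in $b$. By the
two facts above, (\ref{interpeq}) is equivalent to the triangular system
\begin{align}
\label{triang}
\Gamma_rB_r&=\Big[p(b)-\sum_{s>r}B_s\cdot\nabla^{(s)}f_b(x)\Big]_r,
\qquad r=n-1,\dots,1,\\
\label{Qformula}
Q_N&=p(0)-\sum_{s\ge1}B_s\cdot\nabla^{(s)}f_0(x).
\end{align}
The claim follows from Lemma \ref{kernel}. $\Box$

\medskip
Letting $x$ vary, we obtain a universal scalar $Q_N$ of weight $-n$ and
universal tensor fields $B_r$. We show that $Q=Q_n$ has the two properties
claimed in Lemma \ref{lemD}.

\subsection{Proof that $Q$ is continuable.}

Let $N$ be large, so that $\epsilon\ne0$, and consider the linear operator
$$A_gu=\epsilon\,Q_Nu+\sum_{r=1}^{n-1}B_r\cdot\nabla^{(r)}u .$$
Since $e^{\epsilon\omega_b}=1+\epsilon f_b$, equation (\ref{interpeq}) says
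that $A_g(e^{\epsilon\omega_b})(x)=\epsilon\,p(b)$. Every normal jet is some
$\omega_b$ plus a constant, and $P$ has weight $-n$. Hence
\begin{equation}
\label{charact}
A_g(e^{\epsilon\omega})=\epsilon\,e^{N\omega}P(e^{2\omega}g)
\quad\text{at $x$, whenever $\omega$ is normal for $g$ at $x$.}
\end{equation}
Every linear operator of order $<n$ can be written in the same shape as $A_g$.
So, by the uniqueness in Lemma \ref{interp}, $A_g$ is the only such operator
that satisfies (\ref{charact}) at all points.

Let $g'=e^{2\phi}g$. A function $\omega$ is normal for $g$ exactly when
$\omega-\phi$ is normal for $g'$. Therefore the operator
$u\mapsto e^{N\phi}A_{g'}(e^{-\epsilon\phi}u)$ also satisfies (\ref{charact}),
and so it equals $A_g$. In other words,
\begin{equation}
\label{covariance}
A_{g'}(e^{-\epsilon\phi}u)\,dV_{g'}=A_gu\,dV_g .
\end{equation}
Now apply the formal adjoint of $A_g$ to the constant function 1:
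$$I_N=A_g^*1=\epsilon\,Q_N+\sum_{r=1}^{n-1}(-1)^r
\nabla_{i_1}\dots\nabla_{i_r}B_r^{i_1\dots i_r}.$$
This is of the form (\ref{defI}), with $Z_N$ universal. Integrating
(\ref{covariance}) for compactly supported $u$ gives
$$\int u\,e^{n\phi}I_N(g')\,dV_g=\int u\,I_N(g)\,dV_g .$$
Thus $I_N$ is a local conformal invariant of weight $-n$, and $Q$ is
continuable.

\subsection{Proof that $P-Q$ has length $\ge k+1$.}

Take $N=n$, so that $f_b=\omega_b$. Let $g=\delta+th$ and fix $x$. The jets
$\omega_b$ depend smoothly on $t$. At $t=0$ the metric $e^{2\omega_b}g$ has the
$n$-jet of a flat metric, by (\ref{flat}). So each curvature factor in $p(b)$
is $O(t)$, and the coefficients of $p$ are $O(t^k)$. By (\ref{triang}), every
$B_r$ is $O(t^k)$.

For $b=0$, (\ref{flat}) shows that $\omega_0=t\phi+O(t^2)$ for some jet $\phi$
at $x$. Hence the sum in (\ref{Qformula}) is $O(t^{k+1})$, and
$e^{2\omega_0}g=\delta+t(h+2\phi\delta)+O(t^2)$. Using (\ref{weylinv}), we
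obtain at the point $x$:
\begin{equation*}
\begin{split}
Q(\delta+th)&=p(0)+O(t^{k+1})=t^kP_k(h+2\phi\delta)+O(t^{k+1})\\
&=t^kP_k(h)+O(t^{k+1})=P(\delta+th)+O(t^{k+1}).
\end{split}
\end{equation*}
This proves Lemma \ref{lemD}, and completes the proof of Theorem \ref{thm}.
$\Box$

\end{document}
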